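\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\makeatletter
\let\c@equation\c@theorem
\makeatother
\renewcommand{\theequation}{\thetheorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hq}{\mathbb{H}}
\newcommand{\del}{\partial}
\newcommand{\Met}{\mathcal{R}}
\newcommand{\rKO}{\widetilde{KO}}
\newcommand{\Top}{\mathit{Top}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Pin}{Pin}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Sp}{Sp}

\title{The Gromoll filtration, the Kirby--Siebenmann class\\ and families of $4$-spheres}
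\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $\alpha$-invariant of homotopy spheres gives homomorphisms
$\pi_{n-d-1}(\Diff(D^d,\del))\to KO_n$. For $n=8j+1$ and $n=8j+2$ with
$j\ge1$, Crowley, Schick and Steimle proved that they are non-zero when
$d\ge 6$. We settle the remaining cases: they are non-zero for $d=5$ and zero
for $d=4$. In terms of the Gromoll filtration,
\[ \alpha(\Gamma^n_{n-5})\neq\{0\}\qquad\text{and}\qquad\alpha(\Gamma^n_{n-4})=\{0\}. \]
The elements for $d=5$ are built from the Kirby--Siebenmann class of
$\Top_5/O_5$. The vanishing for $d=4$ comes from the $\Pin(2)$-equivariant
monopole map. As an application, the space of metrics of positive scalar, Ricci
or sectional curvature on a closed spin $5$-manifold is either empty or has
$2$-torsion in infinitely many homotopy groups.
\end{abstract}

\section{Introduction}

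Write $\Diff(D^d,\del)$ for the group of diffeomorphisms of the $d$-disc which
fix a neighbourhood of the boundary. For $n\ge6$ put
$\Gamma^n=\pi_0(\Diff(D^{n-1},\del))$. By Smale and Cerf \cite{Smale,Cerf},
clutching defines an isomorphism $\Sigma$ from $\Gamma^n$ to the group
$\Theta_n$ of homotopy $n$-spheres. A $k$-parameter family of diffeomorphisms
of $D^d$ can be read as one diffeomorphism of $D^{k+d}$. This gives
homomorphisms
\[ \lambda\colon\pi_{n-d-1}(\Diff(D^d,\del))\to\Gamma^n, \]
whose images $\Gamma^n_{n-d}$ increase with $d$ and form the Gromoll filtration
\cite{G}. Following \cite{CSS}, we call the least $d$ for which a homotopy
sphere lies in $\Gamma^n_{n-d}$ its \emph{disc of origin}. For an exotic sphere
this is at least $4$, by Hatcher's proof of the Smale Conjecture
\cite{Hatcher}.

The index of the real Dirac operator defines a homomorphism
\[ \alpha\colon\Gamma^n\cong\Theta_n\to KO_n . \]
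By Milnor and Adams \cite{Milnor,Adams}, it is non-zero exactly when $n=8j+1$
or $n=8j+2$ with $j\ge1$. A homotopy sphere with $\alpha\ne0$ is a
\emph{Hitchin sphere}. Hitchin \cite{H} showed that such a sphere yields
information about metrics on all spin manifolds whose dimension is at least its
disc of origin, so one wants to know how small this disc can be.

Crowley and Schick \cite[Theorem 1.1]{CS} found elements of order two in
$\pi_{8j-6}(\Diff(D^7,\del))$ which give Hitchin spheres of dimension $8j+2$.
Crowley, Schick and Steimle \cite[Theorem 1.1]{CSS} replaced $D^7$ by $D^6$ and
also treated dimension $8j+1$. To our knowledge this is the best previous
result. It leaves the discs $D^4$ and $D^5$, and our main theorem decides both.

\begin{theorem}\label{thm:main}
Let $n=8j+\epsilon$ with $j\ge1$ and $\epsilon\in\{1,2\}$.
\begin{enumerate}
\item[(a)] There is an element $f_n\in\pi_{n-6}(\Diff(D^5,\del))$ with
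$\alpha(\lambda(f_n))\ne0$ and $2\lambda(f_n)=0$. It satisfies $2f_n=0$ if
$\epsilon=2$, and $4f_n=0$ if $\epsilon=1$.
\item[(b)] Every $f\in\pi_{n-5}(\Diff(D^4,\del))$ has $\alpha(\lambda(f))=0$.
\end{enumerate}
Hence, for $d<n$, the homomorphism $\alpha\colon\Gamma^n_{n-d}\to KO_n$ is split
surjective if $d\ge5$ and zero if $d\le4$. The least disc of origin of an
$n$-dimensional Hitchin sphere is exactly $5$.
\end{theorem}

One finer point stays open: for $\epsilon=1$ we do not know whether $f_n$
itself, and not only the sphere $\lambda(f_n)$, can be chosen of order two.

As in \cite{CS,CSS}, we prove (a) by passing through Morlet's equivalence and
composing with periodic families of maps. The difference lies in the first
element. The construction of \cite{CSS} starts from the element of order two in
$\pi_0(\Diff(D^6,\del))\cong\Z/28$, and we do not know that it has a lift of
finite order to $\pi_1(\Diff(D^5,\del))$. We start instead from
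$\pi_3(\Top_5/O_5)\cong\Z/2$, a group which Morlet's equivalence does not see.
The $7$-skeleton of $K(\Z/2,3)$ maps to $\Top_5/O_5$, and a relation between
Stiefel--Whitney classes shows that its ninth homotopy group already contains a
Hitchin sphere.

Part (b) is not vacuous, since $\Diff(D^4,\del)$ is far from contractible
\cite{Watanabe,KPT}. We deduce it from the vanishing of the quaternionic index
for smooth families of $4$-spheres. Baraglia \cite[Section 4]{Bar} proved that
the complex index of such a family vanishes. Complexification kills the classes
which concern us, so we refine his argument to $KO$-theory.

\subsection{Positive scalar curvature}

Let $X$ be a closed spin manifold of dimension $m$. Let $\Met(X)$ be a space of
metrics on $X$ whose Dirac operators are invertible, and assume that it is
invariant under the diffeomorphisms which preserve the spin structure. The main
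examples are the spaces of metrics of positive scalar, positive Ricci and
positive sectional curvature. For $g\in\Met(X)$, Hitchin's index difference is a
homomorphism
\[ A_k\colon\pi_k(\Met(X),g)\to KO_{m+k+1}, \]
see \cite[Proposition 4.6]{H} and \cite[Section 1.1]{CSS}. Choose a disc
$D^m\subset X$. Pulling back $g$ by diffeomorphisms supported in this disc and
applying $A_k$, we obtain
\[ C_k\colon\pi_k(\Diff(D^m,\del))\to\pi_k(\Met(X),g)\to KO_{m+k+1}. \]

\begin{corollary}\label{cor:main}
Let $X$ be a closed spin $5$-manifold, let $g\in\Met(X)$ and let $j\ge1$. Then
\[ A_{8j-5}\colon\pi_{8j-5}(\Met(X),g)\to KO_{8j+1} \]
is non-zero on an element of order $2$ or $4$, and
\[ A_{8j-4}\colon\pi_{8j-4}(\Met(X),g)\to KO_{8j+2} \]
is split surjective. Every closed spin $5$-manifold has a metric with a non-zero
harmonic spinor.

For a closed spin $4$-manifold, on the other hand, $C_k=0$ for all $k$.
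\end{corollary}

For $m\ge6$ the corresponding results are in \cite{CSS}. For positive scalar
curvature, surjectivity of $A_k$ in these degrees was also obtained by surgery
methods, in \cite{BERW} for $m\ge6$ and in \cite{Per} for $m=5$. Those methods do
not apply to Ricci or sectional curvature. The existence of metrics with
harmonic spinors is also asserted, for all $m\ge4$, in \cite{Fa}.

\section{The disc of origin of Hitchin spheres}

Section \ref{subsec:smoothing} collects what we need from smoothing theory. In
Section \ref{subsec:alpha} we describe $\alpha$ by a vector bundle over $\Top/O$
and compute its fourth Stiefel--Whitney class. Section \ref{subsec:skeleton}
contains the main construction, and Section \ref{subsec:a} deduces Theorem
\ref{thm:main}(a) from it. Section \ref{subsec:b}, which is independent of
these, proves Theorem \ref{thm:main}(b). Corollary \ref{cor:main} is proved in
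Section \ref{subsec:cor}.

Unless coefficients are displayed, homology is integral and ordinary cohomology
has coefficients in $\Z/2$.

\subsection{The group $\Diff(D^5,\del)$ and the space $\Top_5/O_5$}
\label{subsec:smoothing}

Let $\Top_d$ be the group of homeomorphisms of $\R^d$ fixing the origin and let
$S\colon\Top_5/O_5\to\Top/O$ be the stabilisation map. For $n\ge6$, smoothing
theory gives an isomorphism $\Psi\colon\Theta_n\cong\pi_n(\Top/O)$. We use the
following classical facts.

\begin{theorem}[Morlet, Burghelea--Lashof, Cerf, Kirby--Siebenmann]
\label{thm:smoothing}
\leavevmode
\begin{enumerate}
\item[(a)] For $n\ge6$ there is an isomorphism
\[ M_*\colon\pi_{n-6}(\Diff(D^5,\del))\cong\pi_n(\Top_5/O_5) \]
with $S_*\circ M_*=\Psi\circ\Sigma\circ\lambda$.
\item[(b)] For $i\le6$ the map $S_*\colon\pi_i(\Top_5/O_5)\to\pi_i(\Top/O)$ is
an isomorphism. These groups are $\Z/2$ for $i=3$ and zero otherwise.
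\end{enumerate}
\end{theorem}

With $PL$ in place of $\Top$, part (a) is \cite[Theorem 4.4]{BL} together with
\cite[Section 2.1]{CS}. One may pass to $\Top$ because
$\Top_5/PL_5\simeq\Top/PL\simeq K(\Z/2,3)$. For this equivalence and for part
(b), see \cite[Essay V, \S5]{KS}. The borderline case $i=6$ is Cerf's theorem
$\pi_0(\Diff(D^5,\del))\cong\Theta_6=0$.

Let $K=K(\Z/2,3)$, with fundamental class $\iota$. Give $K$ a CW structure of
finite type and let $Y\subset K$ be its $7$-skeleton. Let
$\kappa\colon\Top/O\to K$ be the Kirby--Siebenmann class, that is, the map which
is an isomorphism on $\pi_3$. By Theorem \ref{thm:smoothing}(b), both $\kappa$
and $\kappa\circ S$ are $7$-connected. Hence we can fix a map
\begin{equation}\label{eq:t}
t\colon Y\to\Top_5/O_5
\end{equation}
such that $\kappa\circ S\circ t$ is homotopic to the inclusion $Y\subset K$. This
map is all that we shall use about $\Top_5/O_5$.

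\subsection{The $\alpha$-invariant and the Kirby--Siebenmann class}
\label{subsec:alpha}

We recall Sullivan's map $e\colon G/O\to BO$, see \cite[Chapter 5]{MM}. A map
$Z\to G/O$ from a finite complex is represented by a vector bundle $\zeta$ of
rank $8l$ and a map $\tau\colon\Th(\zeta)\to S^{8l}$ of degree one on each
fibre. The map $\tau$ gives $\zeta$ a spin structure, and hence a Thom class
$U_\zeta\in\rKO(\Th(\zeta))$. If $U$ is the Bott class of $S^{8l}$, then
$e(\zeta,\tau)\in\rKO(Z)$ is defined by
\[ \tau^*U=(1+e(\zeta,\tau))\,U_\zeta . \]

For $Z=S^n$, a transverse preimage $N=\tau^{-1}(0)$ is the source of the degree
one normal map which corresponds to $(\zeta,\tau)$. Its $\alpha$-invariant is
the value of $\tau^*U$ on the $KO$-fundamental class of the total space of
$\zeta$. So $e_*\colon\pi_n(G/O)\to\pi_n(BO)=KO_n$ sends this normal map to
$\pm\alpha(N)$.

Let $p\colon\Top/O\to G/O$ be the canonical map and put $\gamma=e\circ p$. Since
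$p_*\circ\Psi$ is the normal invariant of a homotopy sphere,
\begin{equation}\label{eq:alpha}
\alpha=\gamma_*\circ\Psi\colon\Theta_n\to KO_n .
\end{equation}
The same space-level description of $\alpha$ underlies \cite{CSS}. We regard
$\gamma$ as a stable vector bundle over $\Top/O$.

\begin{lemma}\label{lem:w4}
$w_4(\gamma)=\kappa^*(Sq^1\iota)\in H^4(\Top/O)$.
\end{lemma}

\begin{proof}
As $\kappa$ is $7$-connected, $\kappa^*(Sq^1\iota)$ is the only non-zero element
of $H^4(\Top/O)$. So it suffices to prove that $w_4(\gamma)\ne0$. We use the
standard groups $\pi_3(G/O)=0$, $\pi_4(G/O)\cong\Z$ and $\pi_4(G/\Top)\cong\Z$.

Extend the generator of $\pi_3(\Top/O)$ to a map
$c\colon S^3\cup_2e^4\to\Top/O$. Then $p\circ c\simeq y\circ q$, where $q$ is the
collapse map to $S^4$ and $y\in\pi_4(G/O)$. Suppose that $y$ is divisible by
$2$. Then $p\circ c$ is null-homotopic, so $c$ lifts to the fibre
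$\Omega(G/\Top)$ of $p$. The third homotopy group of this fibre is torsion-free,
so $c|_{S^3}$ is null-homotopic. This is a contradiction, and so $y$ is an odd
multiple of a generator.

The $K3$ surface admits a degree one normal map to $S^4$, and its
$\alpha$-invariant generates $KO_4$. Hence $e_*$ is an isomorphism on $\pi_4$,
and $e_*(y)$ is an odd multiple of the quaternionic Hopf bundle. Thus
$w_4(e_*(y))\ne0$. Since $q^*$ is an isomorphism on $H^4$, we get
$c^*w_4(\gamma)\ne0$.
\end{proof}

\subsection{The $7$-skeleton of $K(\Z/2,3)$}\label{subsec:skeleton}

The aim of this subsection is the following result.

\begin{proposition}\label{prop:skeleton}
There is an element $\phi\in\pi_9(Y)$ with $4\phi=0$ and the following property.
If $\xi$ is a stable real vector bundle over $Y$ with $w_4(\xi)=Sq^1\iota|_Y$,
then $\phi^*\xi\ne0\in\pi_9(BO)$.
\end{proposition}

We shall detect $\phi$ by the class
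\[ s=Sq^4Sq^2Sq^1\iota+(Sq^1\iota)(Sq^2Sq^1\iota)\in H^{10}(K). \]
Its two terms are pulled back from $K(\Z,4)$, where they are familiar from
Stong's computation of spin bordism \cite{Stong}. Let
$\beta\colon H_{11}(K;\Z/2)\to H_{10}(K)$ be the Bockstein homomorphism.

\begin{lemma}\label{lem:uw}
There is a class $w\in H_{11}(K;\Z/2)$ such that, with $u=\beta w$,
\begin{enumerate}
\item[(i)] $\langle s,u\rangle=1$,
\item[(ii)] $\langle Sq^2z,u\rangle=0$ for all $z\in H^8(K)$,
\item[(iii)] $\langle Sq^2z,w\rangle=0$ for all $z\in H^9(K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Serre \cite{Serre}, $H^*(K)$ is the polynomial algebra on the classes
$Sq^I\iota$ with $I$ admissible of excess at most $2$. There is no generator in
degree $8$, and the only generator in degree $9$ is $Sq^4Sq^2\iota$. The class
$Sq^5Sq^2Sq^1\iota$ is a generator in degree $11$. Choose $w$ to take the value
$1$ on this generator and to vanish on decomposable classes.

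Steenrod squares preserve decomposability, and
$\langle z,u\rangle=\langle Sq^1z,w\rangle$ for $z\in H^{10}(K)$. So $u$ also
vanishes on decomposable classes, which proves (ii). Statement (i) now follows
from $Sq^1Sq^4=Sq^5$. For (iii) it remains to note that
\[ Sq^2Sq^4Sq^2\iota=Sq^6Sq^2\iota+Sq^5Sq^1Sq^2\iota=0+Sq^5(\iota^2)=0 .\qedhere \]
\end{proof}

To realise $u$ by a cell we use two standard tools. The first is Whitehead's
exact sequence \cite{Wh}. If $Z$ is an $(m-1)$-connected spectrum, or an
$(m-1)$-connected space with $m\ge3$, it reads
\begin{equation}\label{eq:Wh}
\pi_{m+2}(Z)\xrightarrow{h}H_{m+2}(Z)\xrightarrow{b}H_m(Z;\Z/2)
\to\pi_{m+1}(Z)\xrightarrow{h}H_{m+1}(Z).
\end{equation}
Here $h$ is the Hurewicz homomorphism, and $b$ is reduction modulo $2$ followed
by the dual of $Sq^2$. The second tool is homotopy excision
\cite[Proposition 4.28]{HatAT}. If the CW pair $(K,L)$ is $r$-connected and $L$
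is $2$-connected, then $\pi_i(K,L)\to\pi_i(K/L)$ is bijective for $i\le r+2$ and
surjective for $i=r+3$.

\begin{lemma}\label{lem:cell}
There is an element $\psi\in\pi_{10}(K,Y)$ with $4\psi=0$ whose Hurewicz image is
the image of $u$ in $H_{10}(K,Y)$.
\end{lemma}

\begin{proof}
The pair $(K,Y)$ and the space $K/Y$ are $7$-connected, and $Y$ is
$2$-connected. By Lemma \ref{lem:uw}(ii), the image of $u$ in $H_{10}(K/Y)$ lies
in the kernel of $b$. So it is spherical by \eqref{eq:Wh}. By homotopy excision
it is the Hurewicz image of some $\psi\in\pi_{10}(K,Y)$.

To bound the order of $\psi$, let $L$ be the $8$-skeleton of $K$ and consider the
exact sequence
\[ \pi_{10}(L,Y)\to\pi_{10}(K,Y)\to\pi_{10}(K,L). \]
It suffices to show that $2$ annihilates both the image of $\psi$ in the
right-hand group and the whole of the left-hand group.

Put $Z=K/L$. This space is $8$-connected, and homotopy excision and the
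suspension theorem give $\pi_{10}(K,L)\cong\pi_{10}(Z)\cong\pi^s_{10}(Z)$. Apply
\eqref{eq:Wh} with $m=9$ to the smash product of $Z$ with the mod $2$ Moore
spectrum. Its integral homology is $\widetilde H_*(Z;\Z/2)$, and the map
$b\colon H_{11}(Z;\Z/2)\to H_9(Z;\Z/2)$ is again dual to $Sq^2$. By Lemma
\ref{lem:uw}(iii), the image of $w$ therefore comes from
$\pi^s_{11}(Z;\Z/2)$. Taking the Bockstein, we find an element of $\pi_{10}(Z)$
which is annihilated by $2$ and has the same Hurewicz image as $\psi$. By
\eqref{eq:Wh} for $Z$, the kernel of $h\colon\pi_{10}(Z)\to H_{10}(Z)$ is
annihilated by $2$. Hence so is the image of $\psi$.

For the left-hand group, let $PL_*\to L$ be the based path fibration and let $F$
be its part over $Y$. Then $F$ is $6$-connected and
$\pi_{10}(L,Y)\cong\pi_9(F)\cong\pi_9^s(F)$. The space $PL_*$ is contractible and
the fibration is trivial over each $8$-cell, so
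\[ \Sigma F\simeq PL_*/F\simeq(L/Y)\wedge(\Omega L)_+ . \]
Now $L/Y$ is a wedge of $8$-spheres, and $\Omega L$ is simply connected with
$\pi_2(\Omega L)\cong\Z/2$. Thus $\pi_{10}(L,Y)$ is a direct sum of copies of
$\pi_2^s\oplus\pi_2(\Omega L)\cong(\Z/2)^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:skeleton}]
Let $\phi=\del\psi\in\pi_9(Y)$, so that $4\phi=0$. Put $Y'=Y\cup_\phi e^{10}$.
The class $\psi$ extends the inclusion of $Y$ to a map $g\colon Y'\to K$. Since
$Y$ is $7$-dimensional, the $10$-cell is a cycle and $H_{10}(K)\to H_{10}(K,Y)$
is injective. Hence $g_*[e^{10}]=u$, and Lemma \ref{lem:uw}(i) gives
\begin{equation}\label{eq:s}
g^*s\ne0\in H^{10}(Y').
\end{equation}

Suppose that $\phi^*\xi=0$. Then $\xi$ extends over $Y'$. Let $w_i\in H^i(Y')$ be
the Stiefel--Whitney classes of an extension. We have $w_1=w_2=0$ because $Y'$ is
$2$-connected, and $w_4=g^*Sq^1\iota$ because $H^4(Y')\to H^4(Y)$ is injective.
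Wu's formula
\[ Sq^kw_m=\sum_{i=0}^k\binom{m-k+i-1}{i}\,w_{k-i}\,w_{m+i} \]
gives
\[ Sq^2w_4=w_6,\qquad Sq^4w_6=w_4w_6+w_{10},\qquad Sq^2w_8=w_{10}. \]
Therefore
\[ g^*s=Sq^4Sq^2w_4+w_4\,Sq^2w_4=Sq^2w_8 . \]
But $Y'$ has no $8$-cells, so $w_8=0$. This contradicts \eqref{eq:s}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(a)}\label{subsec:a}

Write $P^m=S^{m-1}\cup_4e^m$, with inclusion $i\colon S^{m-1}\to P^m$ and
collapse map $q\colon P^m\to S^m$. We need Adams' periodicity map for these Moore
spaces in a specific unstable dimension. It is well known, and we recall the
construction.

\begin{lemma}[Adams, Toda]\label{lem:Adams}
There is a map $v\colon P^{18}\to P^{10}$ which induces an isomorphism on
$\rKO^*$.
\end{lemma}

\begin{proof}
By \cite[Lemma 5.14 and Proposition 5.15]{Toda}, the element
$\sigma''\in\pi_{13}(S^6)$ has order $4$ and stabilises to an element of order
$4$ in $\pi_7^s$. Let $a\in\pi_{16}(S^9)$ be its threefold suspension. The Toda
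bracket $\{4,a,4\}$ contains $0$ by \cite[Corollary 3.7]{Toda}. So $a$ has a
coextension $S^{17}\to P^{10}$ which is annihilated by $4$, and this extends to
a map $v\colon P^{18}\to P^{10}$.

Up to sign, $q\circ v\circ i$ is the suspension of $a$. The complex
$e$-invariant is injective on $\pi_7^s$, so it takes a value of order $4$ on
$a$. By \cite[Proposition 12.3 and Lemma 12.5]{Adams}, it follows that $v$
induces an isomorphism in complex $K$-theory. The Bott sequence then shows that
$\eta$ acts invertibly on $\rKO^*$ of the mapping cone of $v$. These groups
vanish because $\eta^3=0$ in $KO_*$.
\end{proof}

We now construct the elements. Let $t$ be the map \eqref{eq:t}. By Lemma
\ref{lem:w4}, the bundle $\xi=t^*S^*\gamma$ over $Y$ has
$w_4(\xi)=Sq^1\iota|_Y$. Take $\phi$ from Proposition \ref{prop:skeleton}. Then
\[ x_9:=t_*(\phi)\in\pi_9(\Top_5/O_5) \]
satisfies $4x_9=0$ and $\gamma_*S_*(x_9)\ne0$. Extend $x_9$ to a map
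$\bar x\colon P^{10}\to\Top_5/O_5$. Let $v_j\colon P^{8j+2}\to P^{10}$ be the
composite of $j-1$ suspensions of $v$, with $v_1$ the identity. Define
\[ x_{8j+1}:=\bar x\circ v_j\circ i,\qquad x_{8j+2}:=x_{8j+1}\circ\eta,\qquad
   f_n:=M_*^{-1}(x_n). \]
Since $4i=0$ and $2\eta=0$, we have $4f_{8j+1}=0$ and $2f_{8j+2}=0$.

Next we compute the $\alpha$-invariants. For $y\in\rKO^0(P^{8j+2})$ we claim that
\begin{equation}\label{eq:eta}
i^*y\ne0\quad\Longleftrightarrow\quad\eta y\ne0\in\rKO^{-1}(P^{8j+2}).
\end{equation}
Indeed, $i^*$ is injective on $\rKO^{-1}(P^{8j+2})$ because $KO_{8j+3}=0$, and
multiplication by $\eta$ is an isomorphism $KO_{8j+1}\to KO_{8j+2}$.

Take $y=\bar x^*S^*\gamma\in\rKO^0(P^{10})$. We know that $i^*y\ne0$, so
$\eta y\ne0$ by \eqref{eq:eta}. Lemma \ref{lem:Adams} gives
$\eta\,v_j^*y=v_j^*(\eta y)\ne0$, and so $i^*v_j^*y\ne0$ by \eqref{eq:eta}
again. In other words, $\gamma_*S_*(x_{8j+1})\ne0$. It follows that
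$\gamma_*S_*(x_{8j+2})=\eta\,\gamma_*S_*(x_{8j+1})\ne0$ as well. By Theorem
\ref{thm:smoothing}(a) and \eqref{eq:alpha}, this means that
$\alpha(\lambda(f_n))\ne0$ for $n=8j+1$ and $n=8j+2$.

It remains to prove that $2\lambda(f_{8j+1})=0$. Since $\Top/O$ is an infinite
loop space, it suffices to show that $2(S\circ\bar x)=0$ in the abelian group
$[P^{10},\Top/O]$. This group lies in an exact sequence
\[ \Theta_{10}\xrightarrow{4}\Theta_{10}\xrightarrow{q^*}[P^{10},\Top/O]
   \xrightarrow{i^*}\Theta_9 , \]
where $\Theta_9\cong(\Z/2)^3$ and $\Theta_{10}\cong\Z/6$ \cite{KM,Br}. In
particular $S_*(x_9)$ extends to a map $c\colon S^9\cup_2e^{10}\to\Top/O$. Let
$r\colon P^{10}\to S^9\cup_2e^{10}$ have degree $1$ on the bottom cell and degree
$2$ on the top cell. Then $S\circ\bar x=r^*c+q^*z$ for some $z\in\Theta_{10}$.
The class $2c$ vanishes on the bottom cell, so it factors through some
$z'\in\Theta_{10}$, and $r^*(2c)=q^*(2z')$. Hence
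$2(S\circ\bar x)=q^*(2z'+2z)$. This is zero because $2\Theta_{10}=4\Theta_{10}$.
\qed

\subsection{Families of $4$-spheres: proof of Theorem \ref{thm:main}(b)}
\label{subsec:b}

In dimension $4$ the half-spinor bundles are quaternionic. So a family of closed
spin $4$-manifolds over $B$ has a Dirac index in $KSp(B)=KO^{-4}(B)$.

\begin{theorem}\label{thm:index}
Let $E\to B$ be a smooth fibre bundle over a compact connected manifold, with a
spin structure on the vertical tangent bundle. Suppose that the fibre is a
rational homology $4$-sphere. Then the index of the fibrewise Dirac operator
vanishes in $KSp(B)$.
\end{theorem}

Our input from gauge theory is the finite-dimensional approximation of the
monopole map. It is due to Bauer and Furuta \cite{BF}, and for families to Szymik
\cite{Sz} and Baraglia and Konno \cite{BK}. We use it in the form stated in
\cite[Section 2]{Bar}. Let $\Pin(2)\subset\Sp(1)$ act on quaternionic bundles by
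scalar multiplication. Let $\widetilde\R$ be the sign representation of
$\Pin(2)/S^1$, and write $S^W$ for the fibrewise one-point compactification of a
bundle $W$. As the fibre of $E$ has $b_1=b_2=0$, we obtain:
\begin{itemize}
\item quaternionic bundles $V=B\times\Hq^r$ and $V'$ over $B$, of the same rank
$r\ge1$, such that $[V]-[V']$ is the index;
\item a trivial bundle $W=B\times\widetilde\R^{4l}$;
\item a fibrewise based $\Pin(2)$-equivariant map
$\mu\colon S^{V\oplus W}\to S^{V'\oplus W}$ which restricts to the identity of
$S^W$.
\end{itemize}
The first item holds in $KSp(B)$, and not only in $K(B)$. Indeed, in the
construction $V'$ is a quaternionic subbundle of the target of the Dirac operator
which maps onto the cokernels, and $V$ is its preimage. One then adds common
summands to bring $V$ and $W$ into the stated form.

The proof below follows the Euler class argument of \cite[Sections 4 and 5]{Bar}.
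For a single manifold, $KO$-theory has been applied to the monopole map before,
for instance in \cite{Lin}. The additional step here is a transfer from $\Pin(2)$
to $\Sp(1)$.

\begin{proof}[Proof of Theorem \ref{thm:index}]
Let $S^{4r-1}$ be the unit sphere of $\Hq^r$, and consider the fibre bundle
\[ \pi\colon Q=B\times\bigl(S^{4r-1}/\Pin(2)\bigr)\longrightarrow
   B\times\Hq P^{r-1}. \]
Its fibre is $\Sp(1)/\Pin(2)=\R P^2$. A $\Pin(2)$-vector bundle $N$ over $B$ gives
a real vector bundle $\widehat N=(N\times S^{4r-1})/\Pin(2)$ over $Q$. If $H$ is
the tautological line bundle over $\Hq P^{r-1}$, then
\[ \widehat V=\pi^*\Hom_\Hq(H,\Hq^r),\qquad\widehat V'=\pi^*\Hom_\Hq(H,V'). \]
The bundle $\Hom_\Hq(H,V')$ is spin, since it is associated with a representation
of the simply connected group $\Sp(1)\times\Sp(r)$. The bundle $\widehat W$ is
spin, since it is a sum of $4l$ copies of one line bundle. We write $\chi(N)$ for
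the $KO$-theory Euler class of a spin bundle $N$.

The inclusion $H\subset\Hq^r$ is a nowhere zero section of $\widehat V$. Pushing
to infinity along it shows that the inclusion
$\Th(\widehat W)\to\Th(\widehat V\oplus\widehat W)$ is null-homotopic. Its
composite with the map of Thom spaces induced by $\mu$ is the inclusion
\[ \Th(\widehat W)\to\Th(\widehat V'\oplus\widehat W), \]
which is therefore null-homotopic too. This inclusion pulls the Thom class back
to $\chi(\widehat V')\,U_{\widehat W}$. By the Thom isomorphism,
$\chi(\widehat V')=0\in KO^{4r}(Q)$.

The Euler characteristic of $\R P^2$ is $1$. So the composite of the
Becker--Gottlieb transfer \cite{BG} with $\pi$ is the identity on integral
homology, and hence is a stable equivalence. Thus $\pi^*$ is injective in
$KO$-theory, and
\begin{equation}\label{eq:euler}
\chi(\Hom_\Hq(H,V'))=0\in KO^{4r}(B\times\Hq P^{r-1}).
\end{equation}

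We finish with the splitting principle. Identify $KSp$ with $KO^4$ and put
$x=[H]-[\Hq]$. By the Leray--Hirsch theorem, the $KO$-theory of the projective
bundle of a quaternionic bundle of rank $r$ is free over that of the base, on the
classes $1,x,\dots,x^{r-1}$; see \cite[Section 7]{CF}. Hence
\[ KO^*(B\times\Hq P^{r-1})=KO^*(B)[x]/(x^r), \]
and pulling back to the flag bundle of $V'$ is injective. So we may assume that
$V'=H_1\oplus\dots\oplus H_r$ is a sum of quaternionic line bundles. Put
$x_i=[H_i]-[\Hq]$. Under the isomorphism $\Spin(4)\cong\Sp(1)\times\Sp(1)$, the
two half-spinor bundles of $\Hom_\Hq(H,H_i)$ are $H$ and $H_i$. Its Euler class
is their difference $\pm(x-x_i)$. Now \eqref{eq:euler} becomes
\[ \prod_{i=1}^r(x-x_i)=0\in KO^*(B)[x]/(x^r). \]
The coefficient of $x^{r-1}$ is $-(x_1+\dots+x_r)=[V]-[V']$, which is the index.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
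Represent $f$ by a smooth family of diffeomorphisms of $D^4$, parametrised by
$S^{n-5}$. Extend them to $S^4$ by the identity, and use them to clutch a smooth
bundle $S^4\to E\to S^{n-4}$. The total space is $2$-connected, so the vertical
tangent bundle has a unique spin structure. By Hitchin
\cite[Section 4.3, Proposition 4.4]{H}, the element $\alpha(\lambda(f))$ is the
index of this family in $\rKO^{-4}(S^{n-4})=KO_n$. It vanishes by Theorem
\ref{thm:index}.
\end{proof}

The last assertions of Theorem \ref{thm:main} follow, because $KO_n\cong\Z/2$ and
the groups $\Gamma^n_{n-d}$ increase with $d$.

\begin{remark}
Let $\mathcal C(D^4)$ be the group of pseudoisotopies of the $4$-disc. There is a
fibre sequence
\[ \Diff(D^5,\del)\to\mathcal C(D^4)\to\Diff(D^4,\del), \]
and up to sign its boundary map is the first step of $\lambda$. By Theorem
\ref{thm:main}, the elements $f_n$ are not in the image of this boundary map.
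Hence $\pi_k(\mathcal C(D^4))$ has non-zero $2$-torsion for all $k\equiv3,4$
modulo $8$.
\end{remark}

\subsection{Positive scalar curvature metrics: Corollary \ref{cor:main}}
\label{subsec:cor}

Hitchin proved that $C_k=\alpha\circ\lambda$ \cite[Propositions 4.4 and 4.6]{H}.
As explained in \cite[Section 1.1]{CSS}, his argument uses only that the Dirac
operators are invertible, so it applies to $\Met(X)$.

Let $m=5$. The image of $f_n$ in $\pi_{n-6}(\Met(X),g)$ is mapped by $A_{n-6}$ to
the generator of $KO_n$. It is annihilated by $4$ if $n=8j+1$, and by $2$ if
$n=8j+2$. This proves the statements about $A_{8j-5}$ and $A_{8j-4}$. If no
metric on $X$ had a non-zero harmonic spinor, we could take for $\Met(X)$ the
space of all metrics. That space is contractible, which contradicts what we have
just shown.

Finally, for $m=4$ the homomorphism $C_k$ is given by the index of a family of
$4$-spheres over $S^{k+1}$, as in the proof of Theorem \ref{thm:main}(b). It
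vanishes by Theorem \ref{thm:index}. \qed

\appendix
\section{The $\alpha$-invariant on the Gromoll filtration: table of values}

The table records the homomorphism
$\alpha\circ\lambda\colon\pi_{n-d-1}(\Diff(D^d,\del))\to KO_n$ for all $d<n$,
where $j\ge1$. For all other $n\ge6$ it is zero. Information about other parts of
the Gromoll filtration can be found in \cite{CSS,Wang}.

\begin{center}
\begin{tabular}{|l|l|l|l|}
\hline
 & $n=8j+1$ & $n=8j+2$ & Reference\\ \hline
$d\le3$ & zero & zero & \cite{Hatcher}\\ \hline
$d=4$ & zero & zero & Theorem \ref{thm:main}(b)\\ \hline
$d=5$ & surjective & split surjective & Theorem \ref{thm:main}(a)\\ \hline
$d=6$ & split surjective & split surjective & \cite{CSS}\\ \hline
$d\ge7$ & split surjective & split surjective & \cite{CS,CSS}\\ \hline
\end{tabular}
\end{center}

In the first two dimensions this reads as follows. The subgroup $\Gamma^9_4$ of
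$\Gamma^9\cong(\Z/2)^3$ contains a Hitchin sphere, and $\Gamma^9_5$ does not. The
element of order two in $\Gamma^{10}\cong\Z/6$ lies in
$\Gamma^{10}_5\setminus\Gamma^{10}_6$.

\end{document}
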